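\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\Taut}{\mathsf{T}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
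\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\sst}{\mathrm{ss}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Tot}{Tot}
\renewcommand{\setminus}{\smallsetminus}

\title[Stable cohomology of moduli of sheaves on surfaces]{Stable cohomology of moduli of sheaves on surfaces \\ via the hypercover of destabilizing chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be any smooth complex projective surface, and fix a positive rank and a first Chern class. We prove that the integral cohomology of the moduli stack of semistable sheaves on $S$ stabilizes as $c_2\to\infty$, and that the stable rational cohomology is freely generated by tautological classes. This establishes the conjecture of Coskun and Woolf on stable Betti numbers. The main step is a Lefschetz theorem for the locus of singular sheaves. To prove it, we resolve the locus of sheaves with unstable restriction to a curve by chains of destabilizing subsheaves, and apply the generalized hyperdescent of Tao and Travkin.
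\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper computes the cohomology of the moduli space of sheaves on a surface in any fixed range of degrees, once the second Chern class is large. Earlier results of this kind are recalled in~\ref{intro1}. The theorem and an outline of its proof are in~\ref{intro2}, and~\ref{intro3} explains what hyperdescent contributes.

\subsection{Some stabilization theorems}\label{intro1}

Let $S$ be a smooth connected complex projective surface with an ample divisor $H$. Fix $r\ge1$ and $c_1\in \mathrm{NS}(S)$. Let $M_n$ be the moduli space of Gieseker semistable sheaves with rank $r$, first Chern class $c_1$, and $c_2=n$.

In rank one, $M_n\simeq\Pic^0(S)\times S^{[n]}$. By G\"ottsche's formula~\cite{Go}, each Betti number of this variety is eventually constant in $n$. The limits have the generating series
\begin{equation}\label{series}
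(1-t^2)\prod_{m\ge1}\frac{(1+t^{2m-1})^{2b_1(S)}}{(1-t^{2m})^{b_2(S)+2}}.
\end{equation}

In gauge theory, Atiyah and Jones~\cite{AJ} predicted that the homology of instanton moduli spaces on the four-sphere stabilizes. This was proved in~\cite{BHMM} and extended to ruled surfaces in~\cite{HM}. On an arbitrary closed four-manifold, Taubes~\cite{Ta} identified the direct limit of the homology groups. His theorem does not assert that the limit is attained.

Coskun and Woolf~\cite{CW} conjectured that the Betti numbers of $M_n$ stabilize to~\eqref{series} for every $S$, $H$, $r$ and $c_1$. They proved a form of this for rational surfaces with $K_S\cdot H<0$. Other known cases, which are surveyed in~\cite{CW}, include primitive classes on K3 and abelian surfaces, where the moduli spaces can be deformed to rank one (see~\cite{Yo}). Generation by tautological classes is likewise known for special surfaces, such as the Poisson surfaces treated in~\cite{Ma}.

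For arbitrary $S$, and in particular for surfaces of general type, the best results known to us concern degrees at most two. Gieseker--Li~\cite{GL} and O'Grady~\cite{OG} proved that $M_n$ is irreducible for $n\gg0$, and Li~\cite{Li} computed $b_1$ and $b_2$ in rank two.

\subsection{The main theorem}\label{intro2}

From now on $r\ge2$. Let $\fM_n^{\sst}$ be the moduli stack of Gieseker semistable sheaves, with universal sheaf $\cE$. Let $\Taut$ be the free graded-commutative $\BQ$-algebra on
\[
\bigoplus_{i\ge1,\ 2i>j}H_j(S;\BQ),
\]
where the summand indexed by $(i,j)$ has degree $2i-j$. The slant products $\ch_i(\cE)/\gamma$ define a homomorphism $\Taut\to H^*(\fM_n^{\sst};\BQ)$. Classes in its image are called \emph{tautological}.

\begin{thm*}[\ref{main}]
For each $k$ there is an $n_0$ such that the following hold for $n\ge n_0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Up to isomorphism, the truncated ring $H^{\le k}(\fM_n^{\sst};\BZ)$ does not depend on $n$.
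\item The map $\Taut\to H^*(\fM_n^{\sst};\BQ)$ is bijective in degrees $\le k$.
\end{enumerate}
A single $n_0$ works for all $H$ in a given compact subset of the ample cone.
\end{thm*}

\begin{cor*}[\ref{betti}]
The Betti numbers of the stable locus $M_n^{\mathrm{s}}\subset M_n$ stabilize to~\eqref{series}, and so do the intersection Betti numbers of $M_n$. In particular, if semistability and stability coincide, then the Betti numbers of $M_n$ stabilize to~\eqref{series}.
\end{cor*}

\subsubsection{Remarks}
\begin{enumerate}[label=(\arabic*)]
\item No smoothness is assumed. When strictly semistable sheaves exist, our statements concern the stack, the stable locus, and intersection cohomology. In that case we make no claim about the ordinary cohomology of $M_n$.
\item We do not estimate $n_0$. Nor do we treat stabilization in the Grothendieck ring of varieties, which is also studied in~\cite{CW}, or the Atiyah--Jones problem for the locally free locus.
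\end{enumerate}

\subsubsection{Outline of the proof}\label{outline}
Choose a smooth curve $C\subset S$ whose degree is large compared to $k$. We first show that the cohomology of the moduli stack in degrees $\le k$ is carried by the sheaves which are singular somewhere on $C$. The other sheaves $E$ are of two kinds.

Those for which $E|_C$ is semistable lie in the complements of boundedly many theta divisors. These divisors are ample on the Uhlenbeck compactification, so Artin vanishing applies.

If $E|_C$ is unstable, its destabilizing subsheaves form a contractible poset. By hyperdescent, we may therefore equip $E$ with a chain $W_0\subset\cdots\subset W_m$ of such subsheaves. Their preimages in $E$ form a periodic chain
\[
\cdots\subset E(-C)\subset E_0\subset\cdots\subset E_m\subset E\subset E_0(C)\subset\cdots.
\]
At the generic point of $C$, this is a simplex in the Bruhat--Tits building of $\mathrm{PGL}_r$. Now forget the member $E$. This is a proper map whose fibers are Quot schemes on $C$. The twist by $\oh(C)$ makes their expected dimension large, and we deduce that the part of each fiber where $E$ is locally free along $C$ has no compactly supported cohomology in degrees $\le k$.

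Next, we concentrate the singularities at one point of $C$. Changing the length of the singularity at that point then gives the stabilization isomorphisms. These isomorphisms also show that every class extends over arbitrarily unstable sheaves, and there one can degenerate to rank one.

Several of these steps have precedents. The combination of determinant line bundles with elementary modifications along a curve is O'Grady's method~\cite{OG} for reaching the boundary of the moduli space. Li~\cite{Li} used a Lefschetz argument to compare the moduli space with its boundary. The contraction in~\ref{poset} is the one used by Orlik~\cite{Or} for period domains. The use of Picard bundles in~\ref{lines} follows Fulton and Lazarsfeld~\cite{FL}.

\subsection{Generalized hyperdescent}\label{intro3}

Tao and Travkin~\cite{TT} proved that a diagram of ind-proper maps to $Y$ computes the category of $\mathcal{D}$-modules on $Y$ whenever the \emph{discrete} homotopy types formed by its geometric points are contractible. No Kan condition is required. They applied this to Bott--Samelson varieties, whose points are galleries in a building. We apply the same principle to flag Quot schemes, whose points are destabilizing chains.

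The obvious alternative would be to stratify by the Harder--Narasimhan type of $E|_C$. However, a modification along $C$ can increase the instability of $E$ on $S$ by a fixed amount. This loss would be incurred once for each stratum, and the number of strata grows with $n$. In the hypercover, different numerical types lie in different connected components, and only $k+1$ simplicial degrees matter. The total loss is therefore independent of $n$.

\subsection{Notations and conventions}\label{conv}

Schemes and stacks are over $\BC$, and sheaves of abelian groups live in the analytic topology. The letter $\Lambda$ denotes a finitely generated abelian group. For a locally closed substack $T$, the constant sheaf on $T$ extended by zero is written $\Lambda_T$.

A separated scheme $T$ of finite type is \emph{$k$-null} if $H^i_c(T;\Lambda)=0$ for all $i\le k$ and all $\Lambda$. This holds if $T$ has a finite stratification by $k$-null schemes, or if it admits a morphism to a scheme with $k$-null fibers.

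We may assume that $H$ is very ample. Let $\fM_n$ be the stack of all torsion-free sheaves with invariants $(r,c_1,n)$. For $a\ge0$, let $\fM_n^a$ be the open substack defined by $\mu_{\max}(E)-\mu(E)\le a$. It has finite type~\cite[Thm.~3.3.7]{HL}, and $\fM_n^{\sst}\subset\fM_n^0$. For a stack $\fX$ over $\fM_n$, the preimage of $\fM_n^a$ is denoted $\fX^a$. Put
\[
e(n):=-\chi(E,E)=2rn+O(1).
\]
For a closed subset $Y\subset S$, let $\len_Y(E)$ be the length of the part of $E^{\vee\vee}/E$ supported on $Y$. This function is upper semicontinuous, because it can be computed from $\mathcal{E}xt^1(E,\oh_S)$, which commutes with base change.

\section{Descent and depth}

This section sets up the two topological tools of the proof. It also shows that, for large $n$, low-degree cohomology is insensitive to the stability condition.

\subsection{Hyperdescent for constructible sheaves}

The following is the Betti counterpart of the generalized hyperdescent theorem in~\cite[\S4]{TT}. We include a proof because we need integer coefficients.

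\begin{thm}\label{descent}
Let $f_\bullet:\fX_\bullet\to\fY$ be an augmented simplicial stack of finite type, with each $f_m$ proper and schematic. Assume that, for each geometric point of $\fY$, the simplicial set of its lifts to $\fX_\bullet$ is contractible. Then every constructible sheaf $\cF$ on $\fY$ admits a spectral sequence
\[
E_1^{m,i}=H^i(\fX_m;f_m^*\cF)\Longrightarrow H^{m+i}(\fY;\cF),
\]
compatible with restriction to open substacks of $\fY$.
\end{thm}

\begin{proof}
We must show that $\cF\to\Tot Rf_{\bullet*}f_\bullet^*\cF$ is an isomorphism. By proper base change, we may assume that $\fY$ is a point and $\cF=\Lambda$.

Consider the augmented complex $\BZ[\fX_\bullet]\to\BZ$ of sheaves for the h-topology on schemes of finite type. Exactness in this topology can be tested on valuation rings $V$ with algebraically closed fraction field $\Omega$; see~\cite{GK}. Properness gives $\fX_m(V)=\fX_m(\Omega)$, so the complex is exact by hypothesis.

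The functor $R\Gamma(-;\Lambda)$ is bounded below and satisfies descent for open covers and proper surjections~\cite[\S5.3]{De}. It is therefore given by a complex of h-sheaves $\mathcal{G}$, with $R\Hom(\BZ[X],\mathcal{G})=R\Gamma(X;\Lambda)$. Apply $R\Hom(-,\mathcal{G})$ to the exact complex above.
\end{proof}

\subsection{Depth}

We say that a scheme has \emph{depth $\ge e$} if it is locally the zero set of $c$ functions on a manifold of dimension $\ge e+c$, for some $c$. A stack has depth $\ge e$ if it is covered by smooth charts, of relative dimension $N$ say, which have depth $\ge e+N$. By deformation theory~\cite[\S2.2, \S2.A]{HL}, the stack $\fM_n$ has depth $\ge e(n)$, and a Quot scheme on a smooth curve has depth at least its expected dimension.

\begin{lem}\label{depth}
Let $X$ be a stack of finite type.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose that $X$ has depth $\ge e$ and that $Z\subset X$ is closed of dimension $\le e-d$. If $O\subset X$ is the nonvanishing locus of a section of a line bundle (for example $O=X$), then $H^i(X;\Lambda_O)\to H^i(X\setminus Z;\Lambda_O)$ is bijective for $i<d-1$.
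\item Suppose that $X$ is a scheme of depth $\ge e$ which is proper over an affine scheme, with fibers of dimension $\le e-d$. Then $X$ is $(d-1)$-null.
\item Let $P$ be an open substack of a vector bundle over $X$ whose complement has codimension $\ge d$ in every fiber. Then $H^i(X;\cF)\to H^i(P;\cF)$ is bijective for $i<2d-1$ and every constructible sheaf $\cF$ on $X$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i) and (ii), universal coefficients reduce us to coefficients in a prime field. We use the estimates of~\cite[4.1.1, 4.2.4]{BBD}. Extension by zero from the complement of the zero set of a function is perverse $t$-exact. So restriction to that zero set lowers perverse degrees by at most one. By induction $\Lambda_X\in{}^pD^{\ge e}$, and hence $\Lambda_O\in{}^pD^{\ge e}$.

The $!$-restriction of $\Lambda_O$ to $Z$ lies in ${}^pD^{\ge e}(Z)\subset D^{\ge d}(Z)$, which gives (i). In (ii), the direct image of $\Lambda_X$ lies in ${}^pD^{\ge d}$, and Artin vanishing applies.

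For (iii), let $N$ be the rank of the bundle and let $q:Z\to X$ be the projection from the complement of $P$. Pullback to the total space preserves cohomology. The $!$-restriction to $Z$ of the pullback of $\cF$ is $q^!\cF[-2N]$. It lies in $D^{\ge2d}$ because the fibers of $q$ have dimension $\le N-d$.
\end{proof}

\subsection{Change of stability}

Fix $a\ge0$ and a compact convex subset $\cK$ of the ample cone. Dimension estimates like the next one are standard; compare~\cite{GL,OG}.

\begin{lem}\label{dim}
Let $\fY\subset\fM_n$ be a locally closed substack of finite type, where $n\ge0$. Suppose that for each $E\in\fY$ there is a rational class $H'\in\cK$ with respect to which $E$ is not $\mu$-stable and $\mu_{\max}(E)-\mu(E)\le a$. Then
\[
\dim\fY\le e(n)-n/r+O(1),
\]
where the constant depends only on $S,r,c_1,a,\cK$.
\end{lem}

\begin{proof}
Each $E\in\fY$ fits into a sequence $0\to A\to E\to B\to0$ of nonzero torsion-free sheaves with $\mu(A)\ge\mu(E)$. The Harder--Narasimhan slopes of $A$ and $B$ with respect to $H'$ are then bounded.

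We claim that $\ext^2(F',F)=h^0(\mathcal{H}om(F,F')\otimes K_S)$ is bounded for $F,F'\in\{A,B\}$. Tensor products preserve semistability, so the sheaf on the right has bounded $\mu_{\max}$ with respect to $H'$. The subsheaf generated by its sections therefore has effective determinant of bounded $H'$-degree, and hence of bounded $H$-degree. Being globally generated, it has bounded $\mu_{\max}$ with respect to $H$. The Le Potier--Simpson estimate~\cite[\S3.3]{HL} proves the claim.

It follows that the stack of short exact sequences has local dimension at most
\[
-\chi(A,A)-\chi(B,B)-\chi(B,A)+O(1)=e(n)+\chi(A,B)+O(1)
\]
at our sequence. It remains to bound $\chi(A,B)$.

Write $\nu=c_1/\rk$ and $\Delta=\nu^2/2-\ch_2/\rk$, and put $\xi=\nu_B-\nu_A$. The Bogomolov inequality and the Hodge index theorem bound $\Delta_A$, $\Delta_B$ and $-\xi^2$ from below. They also give $|\xi\cdot K_S|\le-\xi^2/2+O(1)$. We have
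\[
\Delta_E=\frac{r_A\Delta_A+r_B\Delta_B}{r}-\frac{r_Ar_B}{2r^2}\xi^2 .
\]
Riemann--Roch now yields
\[
-\frac{\chi(A,B)}{r_Ar_B}=\Delta_A+\Delta_B-\frac{\xi(\xi-K_S)}2-\chi(\oh_S)
\ge\Delta_A+\Delta_B-\frac{\xi^2}4-O(1)\ge\Delta_E-O(1).
\]
Since $\Delta_E=n/r+O(1)$, we get $\chi(A,B)\le-n/r+O(1)$.
\end{proof}

\begin{prop}\label{change}
Given $k$, $a$ and $\cK\ni H$, the following hold for $n\gg0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Restriction from $\fM_n^a$ to any open substack containing all $\mu$-stable sheaves is bijective on $H^{\le k}(-;\BZ)$.
\item For every rational $H'\in\cK$, the stacks of $H$-semistable and $H'$-semistable sheaves have isomorphic rings $H^{\le k}(-;\BZ)$, compatibly with tautological classes.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) follows from Lemmas~\ref{depth}(i) and~\ref{dim}. For (ii), compare each stack with the open substack of sheaves which are $\mu$-stable for both $H$ and $H'$. A sheaf which is $\mu$-stable for just one of them is strictly $\mu$-semistable for some rational class on the segment between them~\cite[Lem.~4.C.5]{HL}. So the same two lemmas apply.
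\end{proof}

\section{Subbundles on a curve}

Here we study the fibers of the forgetful map described in~\ref{outline}. Let $C$ be a smooth connected projective curve of genus $g$, with a point $p$, and let $F$ be a vector bundle on $C$ of rank $\le r$. No stability assumption is placed on $F$.

A set of \emph{local conditions} on rank $s$ subbundles is a family of open subsets $O_x\subset\Gr(s,F_x)$, indexed by $x\in C$, all but finitely many of which are the whole Grassmannian. A subbundle $A\subset F$ satisfies these conditions if $A_x\in O_x$ for all $x$.

\subsection{Rank one}

Let $Q(F)$ be the Quot scheme of invertible subsheaves $L\subset F$ of a fixed degree $\delta$, and let $\cL$ be the universal subsheaf. Its expected dimension is $e=\chi(F\otimes L^{-1})+g-1$.

\begin{lem}\label{lines}
The following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For each $x\in C$, the line bundle $\cL_x^{-1}$ on $Q(F)$ is ample.
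\item If $e>k$, the map $H^*(\Pic^\delta(C);\BZ)[\eta]\to H^*(Q(F);\BZ)$ which sends $\eta$ to $c_1(\cL_p^{-1})$ is bijective in degrees $\le k$.
\item If $e>k+r(k+1)$, the open subscheme of $Q(F)$ consisting of subbundles which satisfy given local conditions is $k$-null.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Embed $F$ in $N^{\oplus m}$, where $N$ is a line bundle of large degree. Then $Q(F)$ is closed in $Q(N^{\oplus m})=\BP(\mathcal{V}^{\oplus m})$, where $\mathcal{V}$ is a Picard bundle normalized at $x$, and $\cL_x^{-1}$ is the restriction of $\oh(1)$. The dual of $\mathcal{V}$ is ample~\cite{FL}.

(ii) Let $F\subset F^+$ be an inclusion of bundles with cokernel of length one at $p$. Then $Q(F)\subset Q(F^+)$ is the zero set of a section of $\cL_p^{-1}$. Its complement is affine of depth $\ge e+1$, so it is $(k+1)$-null by Lemma~\ref{depth}(ii). Hence $Q(F)$ and $Q(F^+)$ have the same cohomology in degrees $\le k$. Repeating this, we may replace $F$ by $F(mp)$ with $m\gg0$. Then $Q(F)$ is a projective bundle of large rank over $\Pic^\delta(C)$.

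(iii) Call $(x,L)$ \emph{bad} if $L_x\to F_x$ is zero or its image does not belong to $O_x$. Let $B_0\subset Q(F)$ be the open subscheme where $(p,L)$ is not bad. The bad pairs form a closed subset $B_1\subset C\times B_0$, and the scheme $T$ under consideration is the complement in $B_0$ of the image of $B_1$. Let $B_m$ be the $m$-th fiber power of $B_1$ over $B_0$. Proper descent gives a spectral sequence
\[
H^i_c(B_m;\Lambda)\Longrightarrow H^{m+i}_c(T;\Lambda),\qquad m\ge0 .
\]
So it is enough to show that, for $m\le k$, each fiber of $B_m\to C^m$ is $k$-null.

Take the fiber over $(x_1,\dots,x_m)$ and let $X=\{p,x_1,\dots,x_m\}$. Membership in this fiber depends only on the images $I_x$ of the maps $L_x\to F_x$ for $x\in X$. Stratify according to which $I_x$ vanish, and map each stratum to the product of the $\BP(F_x)$ for the remaining $x$. This reduces us to the locus where every $I_x$ is prescribed, with $I_p\ne0$.

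Put $F'=\ker(F\to\bigoplus_{x\in X}F_x/I_x)$. This locus is the open subset of $Q(F')$ on which $\cL_x\to I_x$ is nonzero whenever $I_x\neq0$. It is affine by (i), and it has depth $\ge e-r(k+1)>k$. Apply Lemma~\ref{depth}(ii).
\end{proof}

\subsection{Arbitrary rank}

\begin{prop}\label{subbundles}
Let $T$ be the scheme of subbundles $A\subset F$ which have a fixed rank $0<s<\rk F$ and a fixed degree, and which satisfy given local conditions. If
\[
\mu(F/A)-\mu(A)>(2-1/r)g+(r+2)(k+1),
\]
then $T$ is $k$-null.
\end{prop}

It will be essential that the coefficient of $g$ is smaller than $2$.

\begin{proof}
Let $\delta$ be the least integer with $s(\delta-\mu(A))-(s-1)(g-1)>k$. Then
\[
\delta\le\mu(A)+(1-1/r)g+k+1.
\]
Let $\pi:T'\to T$ be the relative Quot scheme of invertible subsheaves $N^{-1}\subset A^\vee$ with $\deg N=\delta$. Its fibers have expected dimension $>k$. The classes in Lemma~\ref{lines}(ii) are defined on all of $T'$, so $\tau^{\le k}R\pi_*\Lambda$ is a direct sum of shifted constant sheaves, one of which is $\Lambda$. Consequently $H^i_c(T;\Lambda)$ injects into $H^i_c(T';\Lambda)$ for $i\le k$. We are reduced to showing that $T'$ is $k$-null.

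A point of $T'$ gives a nonzero map $A\to N$. Let $A'$ be its kernel and $N(-D)$ its image. Stratify $T'$ by $\deg D$, and map each stratum to the scheme of pairs $(D,\,A'\subset F)$. A fiber of this map consists of the line subbundles $A/A'\subset F/A'$ of degree $\delta-\deg D$ which satisfy certain local conditions. Its expected dimension is
\[
\rk(F/A)\cdot\big(\mu(F/A)-\delta+\deg D+1-g\big).
\]
The second factor is at least $\mu(F/A)-\mu(A)-(2-1/r)g-k$, which exceeds $k+r(k+1)$. Lemma~\ref{lines}(iii) finishes the proof.
\end{proof}

\section{A Lefschetz theorem for singular sheaves}

We now prove that low-degree cohomology is carried by the sheaves which are very singular at a fixed point $p\in S$. The statement allows a bounded loss in the parameter $a$.

\subsection{Statements}

\subsubsection{Definition}
A \emph{system} is a collection of abelian groups $G_n^a$ together with transitive restriction maps $G_n^{a'}\to G_n^a$ for $a'\ge a$. It is \emph{negligible} if, for each $a$, there is an $a'\ge a$ such that $G_n^{a'}\to G_n^a$ vanishes for all sufficiently large $n$. Negligible systems are closed under subobjects, quotients, extensions, and shifting $n$ by a constant.

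Let $\fD_{n,\ell}\subset\fM_n$ be the closed substack defined by $\len_p(E)\ge\ell$.

\begin{thm}\label{lefschetz}
For all $i$ and $\ell$, the system $H^i(\fM_n^a,\fD_{n,\ell}^a;\BZ)$ is negligible.
\end{thm}

\subsubsection{The curve}\label{curve}
Fix $k$. A smooth curve $C\in|dH|$ has genus $g$ with $2g-2=C^2+K_S\cdot C$. Hence
\[
C^2-(2-1/r)g=g/r-K_S\cdot C-2,
\]
which grows quadratically in $d$. We choose $C$ to pass through $p$, with $d$ so large that
\begin{equation}\label{large}
C^2>(2-1/r)g+(r+2)(k+1).
\end{equation}

Restriction to $C$ takes flat families of torsion-free sheaves to flat families. Moreover, $E$ is locally free along $C$ if and only if $E|_C$ is torsion-free. Let $\fL_n\subset\fM_n$ be the open substack of such sheaves. We will deduce the theorem from the following statement.

\begin{prop}\label{alongC}
For $i\le k$ and every $\Lambda$, the system $H^i(\fM_n^a;\Lambda_{\fL_n})$ is negligible.
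\end{prop}

Let $\fU_n\subset\fL_n$ be the open substack where $E|_C$ is a semistable bundle, and let $\fZ_n=\fM_n\setminus\fU_n$. The next two subsections treat $\fZ_n$ and $\fU_n$ in turn.

\subsection{The hypercover of destabilizing chains}

Let $F$ be a coherent sheaf of rank $r$ on $C$, over any algebraically closed extension of $\BC$. A subsheaf $W\subset F$ is \emph{destabilizing} if
\[
\phi(W):=r\deg W-\rk W\cdot\deg F>0.
\]
Degrees include the length of the torsion, and $W$ need not be saturated. Thus $F$ has a destabilizing subsheaf if and only if it is not a semistable bundle.

\begin{lem}\label{poset}
The poset of destabilizing subsheaves of $F$ is empty or contractible.
\end{lem}

\begin{proof}
If it is nonempty, choose an element $W_*$ of least rank, and of least degree for that rank. Then $W_*$ is minimal. For any destabilizing $W$, the sheaf $W\cap W_*$ either equals $W_*$ or has $\phi\le0$. In both cases
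\[
\phi(W+W_*)=\phi(W)+\phi(W_*)-\phi(W\cap W_*)\ge\phi(W)>0.
\]
The inclusions $W\subset W+W_*\supset W_*$ give a homotopy from the identity to a constant map.
\end{proof}

\subsubsection{Definition}
Let $\fX_m$ be the stack of sheaves $E\in\fM_n$ equipped with a weakly increasing chain $W_0\subset\cdots\subset W_m$ of destabilizing subsheaves of $E|_C$. Over $\fM_n^a$, only finitely many ranks and degrees occur, so $\fX_m^a$ is a finite disjoint union of relative flag Quot schemes. With reduced structures, we obtain an augmented simplicial stack $\fX_\bullet^a\to\fZ_n^a$. By Lemma~\ref{poset}, it satisfies the hypotheses of Theorem~\ref{descent}.

We continue to write $\Lambda_{\fL_n}$ for the pullbacks of this sheaf. Put $b:=C\cdot H$.

\begin{lem}\label{chains}
For all $n,a,m$ and all $i\le k$, the restriction map
\[
H^i(\fX_m^{a+2b};\Lambda_{\fL_n})\to H^i(\fX_m^a;\Lambda_{\fL_n})
\]
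is zero.
\end{lem}

\begin{proof}
It suffices to treat the open and closed substack $\fX\subset\fX_m$ on which the $W_j$ have given ranks and degrees. Let $E_j\subset E$ be the preimage of $W_j$. Then $\fX$ is the stack of chains of torsion-free sheaves
\[
E_0\subset\cdots\subset E_m\subset E\subset E_0(C)
\]
with given numerical invariants. Let $\fX'\subset\fX$ be the open substack defined by $\mu_{\max}(E_0)-\mu(E_0)\le a+b$. The inclusions $E(-C)\subset E_0\subset E\subset E_0(C)$ show that
\[
\fX^a\subset\fX'\subset\fX^{a+2b}.
\]
We will prove that $H^i(\fX';\Lambda_{\fL_n})=0$ for $i\le k$.

Forgetting $E$ defines a map from $\fX'$ to a stack $\fB$ of chains $E_0\subset\cdots\subset E_m\subset E_0(C)$. This map is the relative Quot scheme of the $\oh_C$-module $F:=E_0(C)/E_m$, so it is proper. By proper base change, it is enough to show that, in each fiber, the open subset $T$ where $E$ is locally free along $C$ is $k$-null.

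A point of the fiber is a sequence $0\to A\to F\to B\to0$ in which
\[
A=E/E_m=(E|_C)/W_m,\qquad B=E_0(C)/E=W_0\otimes\oh_S(C).
\]
At a point of $T$, the sheaf $B$ is nonzero and locally free on $C$, because $W_0\subset E|_C$. Let $\bar F$ be the quotient of $F$ by its torsion. The points of the fiber at which $B$ is locally free correspond to subbundles $\bar A\subset\bar F$, where $\bar A$ is $A$ modulo torsion.

Among these points, $T$ is cut out by local conditions. To see this, let $x\in C$ and compute $\Tor$ over $\oh_S$. Since $\Tor_2(B,\BC_x)=0$, we have
\[
\Tor_1(E,\BC_x)=\ker\big(\Tor_1(E_0(C),\BC_x)\to\bar F(-C)_x\to B(-C)_x\big).
\]
The first arrow is constant along the fiber. So the vanishing of this kernel is an open condition on the subspace $\bar A_x\subset\bar F_x$. The condition is vacuous except at the finitely many singular points of $E_0$.

Finally, we compare slopes, assuming that $T$ is nonempty. Since $\phi(A)=-\phi(W_m)<0$, the sheaf $A$ has positive rank, and
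\[
\mu(\bar A)\le\mu(A)<\mu(E|_C)<\mu(W_0)=\mu(B)-C^2 .
\]
By~\eqref{large} and Proposition~\ref{subbundles}, the scheme $T$ is $k$-null.
\end{proof}

\begin{cor}\label{unstable}
For $i\le k$, the system $H^i(\fZ_n^a;\Lambda_{\fL_n})$ is negligible.
\end{cor}

\begin{proof}
By Theorem~\ref{descent}, it has a filtration whose graded pieces are subquotients of the systems $H^{i-m}(\fX_m^a;\Lambda_{\fL_n})$ for $0\le m\le i$. These are negligible by Lemma~\ref{chains}.
\end{proof}

\subsection{Semistable restrictions}

Let $G$ be a nonzero vector bundle on $C$ such that $\chi(E|_C\otimes G)=0$ for $E\in\fM_n$. The locus $\fU_{n,G}$ where $R\Gamma(C,E|_C\otimes G)=0$ is the nonvanishing locus of a canonical section $\theta_G$ of the line bundle $\det R\Gamma(C,\cE|_C\otimes G)^{-1}$.

We will use the following theorem of Le Potier and Li; see~\cite[\S8.1, Thms.~8.2.8 and 8.2.11]{HL}. Let $M'\subset M_n$ be the moduli space with a fixed determinant. Let $\cL_1$ be the determinant line bundle on $M'$ attached to the class $u_1=-r[\oh_H]+\chi(E|_H)[\oh_p]$. Then a positive power of $\cL_1$ is the pullback of an ample line bundle under a morphism from $M'$ to a projective scheme. If two sheaves have the same image, then their Jordan--H\"older gradings for slope stability have isomorphic double duals.

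\begin{lem}\label{theta}
Fix $G$, $a$ and $i$. Then $H^i(\fM_n^a;\Lambda_{\fU_{n,G}})=0$ for $n\gg0$.
\end{lem}

\begin{proof}
By Lemmas~\ref{depth}(i) and~\ref{dim}, we may replace $\fM_n^a$ by $\fM_n^{\sst}$.

Next, we replace this stack by a projective scheme. For $h\gg0$, depending on $n$, consider pairs $(E,\sigma)$ where $E\in\fM_n^{\sst}$ and $\sigma:\oh_S(-hH)\to E$ is a nonzero map which factors through no proper subsheaf with the same reduced Hilbert polynomial as $E$. These are the stable pairs for a small stability parameter, and they have a fine projective moduli scheme $P$; see~\cite{LP} and~\cite[\S12]{JS}.

The scheme $P$ is open in the vector bundle over $\fM_n^{\sst}$ with fiber $H^0(E(hH))$. Let $N$ be the rank of this bundle. The subsheaves to be avoided form a bounded family independent of $h$, so the fiberwise codimension of the complement of $P$ tends to infinity with $h$. By Lemma~\ref{depth}(iii), it suffices to prove that $\{\theta_G\ne0\}\subset P$ is $i$-null. This can be checked on each fiber $P'$ of $\det:P\to\Pic(S)$. Note that $P'$ has depth $\ge N+e(n)-h^1(\oh_S)$.

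In $K(S)$, the class $r[G]+d\rk(G)u_1$ is represented by a zero-cycle of degree zero. The determinant line bundle of such a class is trivial for a family with fixed determinant. Hence $\theta_G^r|_{P'}$ is a section of the pullback of $\cL_1^{d\rk(G)}$. Let $P'\to Y$ be the Stein factorization of the map given by the theorem quoted above. A power of $\theta_G$ descends to a section of an ample line bundle on $Y$. Therefore $\{\theta_G\ne0\}\subset P'$ is proper over an affine open subset of $Y$.

It remains to bound the fibers of $P'\to Y$. If a fiber contains no $\mu$-stable sheaf, its dimension is at most $N+e(n)-n/r+O(1)$ by Lemma~\ref{dim}. Otherwise all its sheaves have the same $\mu$-stable double dual $V$. Their colength $\ell$ in $V$ is at most $n+O(1)$ by the Bogomolov inequality. The Quot scheme of length $\ell$ quotients of $V$ has dimension $(r+1)\ell$ by~\cite[Thm.~6.A.1]{HL}. Since $r+1\le2r-1$, the same bound holds.

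Lemma~\ref{depth}(ii) now gives vanishing in degrees below $n/r-O(1)$, with a constant independent of $h$.
\end{proof}

\subsubsection{Proof of Proposition~\ref{alongC}}
By Faltings' criterion~\cite{Fa}, $E|_C$ is a semistable bundle if and only if $E\in\fU_{n,G}$ for some $G$. The stack of semistable bundles on $C$ of rank $r$ and degree $c_1\cdot C$ is quasi-compact. So there are bundles $G_1,\dots,G_c$, independent of $n$, with $\fU_n=\bigcup_j\fU_{n,G_j}$.

We have $\fU_{n,G}\cap\fU_{n,G'}=\fU_{n,G\oplus G'}$. Thus $\Lambda_{\fU_n}$ has a \v{C}ech resolution with $c$ terms, each a finite sum of sheaves of the form $\Lambda_{\fU_{n,G}}$. Applying Lemma~\ref{theta} in degrees $<k+c$, we find that $H^i(\fM_n^a;\Lambda_{\fU_n})=0$ for $i\le k$ and $n\gg0$. Now combine Corollary~\ref{unstable} with the exact sequence
\[
0\to\Lambda_{\fU_n}\to\Lambda_{\fL_n}\to\Lambda_{\fL_n\cap\fZ_n}\to0.
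\]
This proves the proposition. \hfill$\square$

\subsection{From the curve to the point}

Before deducing Theorem~\ref{lefschetz}, we show that long singularities on the affine curve $C^\circ:=C\setminus\{p\}$ contribute nothing in low degrees.

\begin{lem}\label{long}
Let $V$ be a torsion-free sheaf of rank $r$ which is locally free along $C$. The scheme of subsheaves $E\subset V$ such that $V/E$ has length $m$ and is supported on $C^\circ$ is $(m-1)$-null.
\end{lem}

\begin{proof}
We will stratify this scheme by smooth affine varieties of dimension $\ge m$. This suffices by Lemma~\ref{depth}(ii).

Given $E$, let $E^\sharp\subset E(C)$ be the preimage of the zero-dimensional torsion of $E(C)/E$. Then $E\subset E^\sharp\subset V$, and the length of $E^\sharp/E$ equals the length $\tau(E)$ of the torsion of $E|_C$. So the sequence $E\subset E^\sharp\subset E^{\sharp\sharp}\subset\cdots$ ends at $V$, and the values of $\tau$ on its terms add up to $m$.

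Fix a complete flag in the generic fiber of $V|_C$. For each term of the sequence, it induces a flag of subbundles in the restriction to $C$ modulo torsion. Stratify by the values of $\tau$ and the degrees of all these subbundles.

We build each stratum by starting from $V$ and working backwards. Suppose that $E^\sharp$ is given. Put $F=E^\sharp|_C$, and write $\tau'=\tau(E^\sharp)$ and $\tau=\tau(E)$. The possible $E$ correspond to the locally free subsheaves $E/E^\sharp(-C)\subset F$ of colength $\tau$. Such a subsheaf amounts to the following data:
\begin{itemize}
\item A subsheaf $A$ of $F/F_{\mathrm{tors}}$ of colength $\tau-\tau'$, with quotient supported on $C^\circ$. The colengths $j_1,\dots,j_r$ of its graded pieces are prescribed. So these $A$ form an iterated affine space bundle over $\prod_i\Sym^{j_i}(C^\circ)$, a smooth affine variety of dimension $\tau-\tau'$.
\item A lift of $A$ to $F$. The lifts form an affine space under $\Hom(A,F_{\mathrm{tors}})$, which has dimension $r\tau'$.
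\end{itemize}
On a reduced stratum all the sheaves involved are flat, so this description is valid in families. Each step is therefore a smooth affine morphism of relative dimension at least $\tau-\tau'+r\tau'\ge\tau$. Summing over the steps gives the claim.
\end{proof}

\subsubsection{Proof of Theorem~\ref{lefschetz}}
Take $k\ge i$ and choose $C$ as in~\ref{curve}. Let $\fV_{n,m}\subset\fM_n$ be the locally closed substack where $\len_C(E)=m$ and $\len_p(E)<\ell$. On each $\fM_n^a$, the sheaf $\BZ_{\fM_n\setminus\fD_{n,\ell}}$ has a finite filtration with graded pieces $\BZ_{\fV_{n,m}}$.

Let $\fQ$ be the stack of inclusions $E\subset V$ where $E\in\fM_n$, $V\in\fM_{n-m}$, and $V/E$ is supported on $C$. It is closed in a relative Quot scheme over $\fM_{n-m}$. It is also proper over $\fM_n$, because $V\subset E(mC)$. Both projections preserve $\mu_{\max}$. A sheaf $E$ in the image has $\len_C(E)=m$ exactly when $V\in\fL_{n-m}$, and in that case $V$ is determined by $E$. Proper base change gives
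\[
H^i(\fM_n^a;\BZ_{\fV_{n,m}})\simeq H^i(\fM_{n-m}^a;\mathcal{C}_m),
\]
where $\mathcal{C}_m$ is a complex extended by zero from $\fL_{n-m}$. Its stalk at $V\in\fL_{n-m}$ is the compactly supported cohomology of the scheme of length $m$ quotients of $V$ which are supported on $C$ and have length $<\ell$ at $p$.

\emph{Large $m$.} Suppose that $m\ge\ell+k$. Stratify this scheme by the length at $p$, and map each stratum to the punctual Quot scheme at $p$. The fibers are $k$-null by Lemma~\ref{long}. So the displayed group vanishes for all $n$ and $a$.

\emph{Small $m$.} There remain finitely many values of $m$, independent of $n$ and $a$. Stratify the support cycles in $\Sym^m(C)$ by their multiplicity at $p$ and their multiplicities on $C^\circ$. Let $B$ be a stratum. Locally on $\fL_{n-m}\times B$, trivialize $V$ on the $m$-th infinitesimal neighborhoods of the support points. This identifies the family of Quot schemes with the one for $\oh_S^{\oplus r}$. Changes of trivialization form connected groups, so they act trivially on the cohomology of the fibers. Hence the higher direct images on $\fL_{n-m}\times B$ are pulled back from constructible sheaves on $B$ which do not depend on $n$.

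Pushing forward along $B$, we see that $\mathcal{C}_m$ is an iterated extension of objects $\Lambda_{\fL_{n-m}}[-j]$ with $j\ge0$, drawn from a fixed finite list of pairs $(\Lambda,j)$. By Proposition~\ref{alongC}, the displayed groups form a negligible system. The theorem follows, since negligible systems are closed under extensions. \hfill$\square$

\section{Stabilization}

We construct maps which compare different values of $n$, and use Theorem~\ref{lefschetz} to show that they are isomorphisms. A degeneration to rank one then identifies the limit. Fix $k\ge1$. Coefficients are integral unless indicated otherwise.

\subsection{The stabilization maps}

\begin{prop}\label{psi}
For each $j\ge k$ there are graded ring homomorphisms
\[
\psi_j:H^{\le k}(\fM_{n+j}^a)\to H^{\le k}(\fM_n^a),
\]
defined for all $n$ and $a$, and compatible with restriction in $a$. For fixed $j$ and $a=0$, they are bijective when $n\gg0$.
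\end{prop}

The construction rests on a known property of the punctual Quot scheme $Q_j$, which parametrizes length $j$ quotients of $\oh_{S,p}^{\oplus r}$.

\begin{lem}\label{punctual}
If $j\ge k$, the Chern classes of the universal quotient define a map $\BZ[z_1,z_2,\dots]\to H^*(Q_j)$ which is bijective in degrees $\le k$. Here $z_i$ has degree $2i$.
\end{lem}

\begin{proof}
The inclusion of $Q_j$ into the moduli space of framed sheaves on $\BP^2$ of rank $r$ and $c_2=j$ is a homotopy equivalence. The cohomology is torsion-free, and
\[
\sum_jP_t(Q_j)\,q^j=\prod_{m\ge1}\prod_{\alpha=1}^r\frac1{1-t^{2(rm-\alpha)}q^m};
\]
see~\cite[\S3]{NY}. The framed moduli space is a quiver variety, so the map in the lemma is surjective by integral Kirwan surjectivity~\cite{MN}.

The numbers $rm-\alpha$ run through the nonnegative integers once each, and $m\le2(rm-\alpha)$ whenever $rm-\alpha>0$. So for $2i\le j$, the rank of $H^{2i}(Q_j)$ is the number of partitions of $i$. This proves injectivity.
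\end{proof}

\subsubsection{The correspondence}
Let $\fN^a$ be the reduced stack of pairs $(E,E')\in\fM_n^a\times\fM_{n+j}^a$ together with an isomorphism over $S\setminus\{p\}$.

More precisely, let $\mathfrak{m}$ be the ideal sheaf of $p$, let $C$ be a curve through $p$, and let $N$ be an upper bound for $\len_p$ on both stacks. Then $\fN^a$ classifies chains
\[
E(-NC)\subset E'\subset E(NC)\qquad\text{with}\qquad\mathfrak{m}^NE\subset E',\quad\mathfrak{m}^NE'\subset E.
\]
The last two conditions are closed, so $\fN^a$ is closed in a relative Quot scheme over $\fM_n^a$. By symmetry it is also proper over $\fM_{n+j}^a$. Here we use that $E$ and $E'$ have the same $\mu_{\max}$. Increasing $N$ does not change the reduced stack.

The sheaves $E$ and $E'$ have the same double dual, which is free at $p$. Hence the fiber of $\fN^a$ over $E$ is homeomorphic to $Q_{\len_p(E)+j}$, and its fiber over $E'$ is homeomorphic to $Q_{\len_p(E')-j}$.

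Let $z_i\in H^{2i}(\fN^a)$ be the Chern classes of the virtual bundle $R\Gamma(S,\cE)-R\Gamma(S,\cE')$. On a fiber of either projection, this virtual bundle is plus or minus the universal quotient, up to a trivial summand.

\subsubsection{Proof of Proposition~\ref{psi}}
Since $j\ge k$, Lemma~\ref{punctual} applies to every fiber of $\pi:\fN^a\to\fM_n^a$. The monomials $z^\alpha$ of degree $\le k$ define a map
\[
\bigoplus_\alpha\BZ[-\deg z^\alpha]\to\tau^{\le k}R\pi_*\BZ,
\]
which is an isomorphism by proper base change. Thus $H^*(\fN^a)$ agrees with $H^*(\fM_n^a)[z_1,z_2,\dots]$ in degrees $\le k$. We define $\psi_j$ by pulling back to $\fN^a$ and setting every $z_i$ equal to zero.

The closed substacks $\fD_{n,k}^a$ and $\fD_{n+j,k+j}^a$ have the same preimage in $\fN^a$. On this preimage, Lemma~\ref{punctual} applies to the fibers of \emph{both} projections. So, in degrees $\le k$, its cohomology modulo the $z_i$ is identified with the cohomology of either substack. This gives a commutative square
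\[
\begin{array}{ccc}
H^{\le k}(\fM_{n+j}^a)&\xrightarrow{\ \psi_j\ }&H^{\le k}(\fM_n^a)\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
H^{\le k}(\fD_{n+j,k+j}^a)&\xrightarrow{\ \sim\ }&H^{\le k}(\fD_{n,k}^a).
\end{array}
\]
By Theorem~\ref{lefschetz}, the vertical maps have negligible kernels and cokernels. Hence so does $\psi_j$.

Choose $a$ such that restriction from level $a$ to level $0$ kills $\ker\psi_j$ and $\operatorname{coker}\psi_j$ for $n\gg0$. By Proposition~\ref{change}(i), these same restriction maps are bijective for $n\gg0$. So the kernel and cokernel vanish at level $0$. \hfill$\square$

\subsection{Degeneration to rank one}

\subsubsection{Rank one}\label{rankone}
The stack of torsion-free sheaves of rank one with a given first Chern class and $c_2=m\ge0$ is
\[
\fR_m\simeq B\BG_m\times\Pic^0(S)\times S^{[m]}.
\]
The K\"unneth components of $\ch_1$ of its universal sheaf generate the rational cohomology of the first two factors. By a theorem of Li, Qin and Wang~\cite{LQW}, those of the Chern character of the universal ideal sheaf generate $H^*(S^{[m]};\BQ)$. So $\Taut\to H^*(\fR_m;\BQ)$ is surjective for every $m$.

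Counting generators shows that the Poincar\'e series of $\Taut$ is~\eqref{series} divided by $1-t^2$. G\"ottsche's formula then implies that this surjection is bijective in degrees $\le k$ for $m\gg0$.

\begin{lem}\label{serre}
For each $n$ there is an $a$ such that the image of
\[
H^{\le k}(\fM_n^a;\BQ)\to H^{\le k}(\fM_n^0;\BQ)
\]
consists of tautological classes.
\end{lem}

\begin{proof}
Take $h\gg0$ and put $N=\oh_S(-hH)^{\oplus(r-1)}$. Let $\fP$ be the stack of injections $N\to E$ with torsion-free cokernel, where $E\in\fM_n^0$. It is open in the vector bundle over $\fM_n^0$ with fiber $\Hom(N,E)$. Its complement consists of the maps which drop rank along some curve. Indeed, $N$ is reflexive, so the cokernel of an injection has no zero-dimensional torsion.

We claim that, for any given $c$, this complement has fiberwise codimension $\ge c$ once $h$ is large. By boundedness, we may assume that for every $E$ the sections of $E(hH)$ take arbitrary values at any $c$ points. Given $E$, choose $2c$ smooth hyperplane sections which avoid its singular points, with no three concurrent. Every curve meets their union in at least $c$ distinct points. Dropping rank at $c$ given points of this union has codimension $2c$, while the points vary in dimension $c$. This proves the claim. By Lemma~\ref{depth}(iii), we may assume that $\fP\to\fM_n^0$ is bijective on $H^{\le k}$.

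On $\fP$ there is a universal extension $0\to N\to\cE\to\cF\to0$, and $\cF$ defines a map $\fP\to\fR_m$ for some $m$. Multiplying the extension class by $t\in\mathbb{A}^1$ gives a map $\mathbb{A}^1\times\fP\to\fM_n$. At $t=1$ it is the forgetful map. At $t=0$ it factors through the map $\fR_m\to\fM_n$ given by $F\mapsto N\oplus F$.

Both $\mathbb{A}^1\times\fP$ and $\fR_m$ have finite type, so they map into $\fM_n^a$ for some $a$. By homotopy invariance, the pullback to $\fP$ of a class on $\fM_n^a$ comes from $\fR_m$. By~\ref{rankone}, it is a polynomial in the K\"unneth components of $\ch(\cF)=\ch(\cE)-\ch(N)$. Hence it is tautological.
\end{proof}

\subsection{The stable cohomology}

We can now assemble the results announced in~\ref{intro2}.

\begin{thm}\label{main}
For each $k$ there is an $n_0$ such that the following hold for $n\ge n_0$.
\begin{enumerate}[label=\textup{(\roman*)}]
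\item Up to isomorphism, the truncated ring $H^{\le k}(\fM_n^{\sst};\BZ)$ does not depend on $n$.
\item The map $\Taut\to H^*(\fM_n^{\sst};\BQ)$ is bijective in degrees $\le k$.
\end{enumerate}
A single $n_0$ works for all $H$ in a given compact subset of the ample cone.
\end{thm}

\begin{proof}
By Proposition~\ref{change}, it suffices to treat one polarization, and we may replace $\fM_n^{\sst}$ by $\fM_n^0$. Choose $n_0$ so that $\psi_k$ and $\psi_{k+1}$ are bijective at level $0$ for all $n\ge n_0$. Then (i) follows from the isomorphisms
\[
H^{\le k}(\fM_n^0)\xleftarrow{\ \psi_{k+1}\ }H^{\le k}(\fM_{n+k+1}^0)\xrightarrow{\ \psi_k\ }H^{\le k}(\fM_{n+1}^0).
\]

\emph{Surjectivity in \textup{(ii)}.} Fix $n\ge n_0$ and $x\in H^{\le k}(\fM_n^0;\BQ)$. Let $a$ be the number which Lemma~\ref{serre} provides for this $n$. By Proposition~\ref{change}(i), we can choose $m$ so large that
\[
H^{\le k}(\fM_{n+mk}^a;\BQ)\to H^{\le k}(\fM_{n+mk}^0;\BQ)
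\]
is bijective. Write $x=\psi_k^m(y)$, where $\psi_k^m$ is the $m$-fold composite, and extend $y$ to a class $\tilde y$ on $\fM_{n+mk}^a$. The maps $\psi_k$ are defined at every level and commute with restriction. So $\psi_k^m(\tilde y)$ is an extension of $x$ to $\fM_n^a$. Lemma~\ref{serre} shows that $x$ is tautological.

\emph{Injectivity in \textup{(ii)}.} Take $a=|c_1\cdot H|$, and form $\fR_n$ with first Chern class $c_1$. The rule $F\mapsto F\oplus\oh_S^{\oplus(r-1)}$ defines a map $\fR_n\to\fM_n^a$ which respects tautological classes. By~\ref{rankone}, the map $\Taut\to H^*(\fM_n^a;\BQ)$ is injective in degrees $\le k$ for $n\gg0$. Since $a$ does not depend on $n$, Proposition~\ref{change}(i) gives the same conclusion for $\fM_n^0$.
\end{proof}

\begin{cor}\label{betti}
The Betti numbers of $M_n^{\mathrm{s}}$ stabilize to~\eqref{series}, and so do the intersection Betti numbers of $M_n$. In particular, if semistability and stability coincide, then the Betti numbers of $M_n$ stabilize to~\eqref{series}.
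\end{cor}

\begin{proof}
By Proposition~\ref{change}(i), Theorem~\ref{main}(ii) also holds for the stack $\fM_n^{\mathrm{s}}$ of stable sheaves. This stack is a $\BG_m$-gerbe over $M_n^{\mathrm{s}}$, and the line bundle $\det(\cE)_p$ has weight $r\ne0$. If $u$ is its first Chern class, then Leray--Hirsch gives
\[
H^*(\fM_n^{\mathrm{s}};\BQ)\simeq H^*(M_n^{\mathrm{s}};\BQ)[u].
\]
So the stable cohomology of $M_n^{\mathrm{s}}$ is $\Taut/(u)$, whose Poincar\'e series is~\eqref{series}.

For $n\gg0$, the scheme $M_n$ is irreducible of the expected dimension. Moreover, if $M_n^\circ$ is the smooth locus of $M_n^{\mathrm{s}}$, then the codimension of $M_n\setminus M_n^\circ$ tends to infinity with $n$; see~\cite{GL,OG}, \cite[\S\S9.3--9.4]{HL} and Lemma~\ref{dim}. Therefore, for fixed $i$ and large $n$,
\[
IH^i(M_n;\BQ)\simeq H^i(M_n^\circ;\BQ)\simeq H^i(M_n^{\mathrm{s}};\BQ),
\]
where the second isomorphism is Lemma~\ref{depth}(i).
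\end{proof}

\end{document}
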